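\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage[hidelinks]{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathcal L}
\newcommand{\dbar}{\overline\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ip}{\mathbin{\lrcorner}}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[The $H^p$-Corona theorem with optimal bound]
{The $H^p$-Corona theorem with optimal bound on pseudoconvex domains with Dini-smooth boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
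We prove the $H^p$-Corona theorem, $0<p\le2$, on every bounded pseudoconvex
domain in $\C^n$ with Dini-smooth boundary, in particular with $C^{1,\alpha}$
boundary. For $m$ generators the bound is $C_\Omega\delta^{-q-1}|\log\delta|$,
where $q=\min\{n,m-1\}$. We then show that for $p=2$ and all $n\ge1$, $m\ge2$
this bound, logarithm included, is attained on a smooth domain. On the disc it is attained
for every $0<p\le\infty$. Thus the best constant in Carleson's Corona theorem
has exact order $\delta^{-2}|\log\delta|$.
\bigskip

\noindent{\textsc{Mathematics Subject Classification} (2020):
32A35, 30H80, 32W05.}

\smallskip

\noindent{\textsc{Keywords}: Corona problem, Hardy spaces, optimal estimates,
$\dbar$-equation.}
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\C^n$ be a domain and let
$g=(g_1,\ldots,g_m)\in H^\infty(\Omega)^m$ satisfy
\begin{equation}\label{eq:data}
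0<\delta\le|g|\le1,\qquad |g|^2=|g_1|^2+\cdots+|g_m|^2 .
\end{equation}
When $\Omega$ is the unit disc $\D$, Carleson's theorem \cite{Carleson} provides
a bounded holomorphic solution of $g\cdot h:=\sum g_jh_j=1$. Uchiyama
\cite{Uchiyama} found a solution of size $C\delta^{-2}|\log\delta|$.
In the other direction, Tolokonnikov \cite{Tolokonnikov} gave data which force the size
$c\delta^{-2}$, and Treil \cite{Treil02} raised this to
$c\delta^{-2}\log|\log\delta|$. To our knowledge, the gap between the estimates of
Treil and Uchiyama has remained open; see \cite{Treil07,ChenXing}.

In several variables bounded solutions need not exist, even on smooth
pseudoconvex domains \cite{Sibony,FS}, and one works in Hardy spaces. Denote by
$C_p(\Omega,m,\delta)$ the infimum of the constants $C$ such that, for all $g$
as in \eqref{eq:data} and all $f\in H^p(\Omega)$, the equation $g\cdot h=f$ has a
holomorphic solution with $\|h\|_{H^p}\le C\|f\|_{H^p}$. The $H^p$-Corona problem
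asks whether this number is finite. For the ball and for strongly pseudoconvex
domains we refer to Amar \cite{Amar} and Andersson--Carlsson \cite{AC}.
Andersson \cite{Andersson,Andersson2} obtained
\[
C_2(\Omega,m,\delta)\le C_\Omega\delta^{-q-1}|\log\delta|,\qquad q=\min\{n,m-1\},
\]
on smooth domains with a plurisubharmonic defining function, and Chen--Xing
\cite{ChenXing} did so on delta-regular domains. Recently Xing \cite{Xing}
reached the same bound for $0<p\le2$ on all bounded pseudoconvex domains with
$C^2$ boundary, and showed by an example that $p>2$ must be excluded.

We weaken the boundary hypothesis in Xing's theorem and prove that its bound is
optimal. Call a $C^1$ boundary \emph{Dini-smooth} if its inward unit normal satisfies
$|\mathbf n(z)-\mathbf n(z')|\le\mu(|z-z'|)$, where $\mu$ is concave and increasing on
$[0,\infty)$, $\mu(0)=0$, and $\int_0^1\mu(x)\,dx/x<\infty$.
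Every $C^{1,\alpha}$ boundary, $\alpha>0$, is Dini-smooth.

\begin{theorem}\label{th:upper}
Let $\Omega\Subset\C^n$ be a pseudoconvex domain with Dini-smooth boundary.
There is a constant $C_\Omega$, depending only on $\Omega$, such that
\[
C_p(\Omega,m,\delta)\le C_\Omega\,\delta^{-q-1}|\log\delta|
\]
for all $0<p\le2$, $m\ge1$ and $0<\delta\le e^{-1}$.
\end{theorem}

\begin{theorem}\label{th:disc}
For every sufficiently small $\delta>0$ there is $g\in H^\infty(\D)^2$ satisfying
\eqref{eq:data} such that every holomorphic solution of $g\cdot h=1$ obeys
\[
\|h\|_{H^p}\ge c_p\,\delta^{-2}|\log\delta|,\qquad 0<p\le\infty,
\]
where $c_p>0$ depends only on $p$. In particular, Uchiyama's estimate is optimal.
\end{theorem}

\begin{theorem}\label{th:lower}
Let $n\ge1$ and $m\ge2$. There are a domain $\Omega\Subset\C^n$ with a $C^\infty$
plurisubharmonic defining function and a constant $c>0$ such that
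\[
C_2(\Omega,m,\delta)\ge c\,\delta^{-q-1}|\log\delta|
\]
for all sufficiently small $\delta>0$. If $q=1$, the same holds for
$C_p$, $0<p\le2$, with $c$ depending on $p$.
\end{theorem}

Two questions are left open. We do not know whether Theorem~\ref{th:upper} extends
to all $C^1$ or Lipschitz boundaries, nor whether a smaller bound holds for a fixed $p<2$
when $q\ge2$.

The proof of Theorem~\ref{th:upper} uses Skoda's method \cite{Skoda}. The weights
involving $g$ and $f$, the integration by parts in the data, and the passage from
Bergman to Hardy norms are taken from \cite{Andersson,ChenXing,Xing}. Those papers
rely on bounded second derivatives of a defining function, which we do not have.
Instead we select the solution $u$ of the $\dbar$-equation for which $bu$ is orthogonal
to the holomorphic functions. With a real factor $b$ this is a device of
Berndtsson--Charpentier \cite{BC}. Our $b$ is complex: it is essentially a transversal derivative of the
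plurisubharmonic weight. The unbounded terms are then absorbed by the Levi form of
the weight itself (Lemma~\ref{lem:pointwise}).

For Theorem~\ref{th:disc} we add zeros to the two generators in turn. Each round increases a sum
of residues by a fixed amount, and about $|\log\delta|$ rounds are possible.
For Theorem~\ref{th:lower} we lift this example to a family of Fermat hypersurfaces and take
traces, as in Cole's example \cite{Gamelin}. We then insert the resulting models into
one smooth domain, in the manner of \cite{Sibony,FS}.

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim} and \ref{sec:proof}, $\Omega$ is as in
Theorem~\ref{th:upper} and $d$ is its boundary distance. The constants in
$\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $\Omega$. We omit the volume element
from integrals over open sets. A vector $\xi\in\C^n$ acts on functions by
$\xi F=\sum\xi_j\partial_jF$, where $\partial_j=\partial/\partial z_j$, and
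\[
\LL_F(\xi,\xi')=\sum_{j,k}(\partial_j\partial_{\bar k}F)\,\xi_j\overline{\xi'_k},
\qquad \LL_F(\xi)=\LL_F(\xi,\xi).
\]
By concavity, $\mu(Cx)\le C\mu(x)$ for $C\ge1$, and $\mu(d)\gtrsim d$.

\subsection{A regularized distance}
We smooth the distance by a convolution with complex radius, in the spirit of the
regularizations of Kiselman and Demailly. Inequality \eqref{eq:gauss} below says that the Levi
form controls how fast the complex tangent spaces turn.

\begin{lemma}\label{lem:distance}
There is a positive $s\in C^\infty(\Omega)$ such that $t:=-\log s$ is plurisubharmonic,
\begin{equation}\label{eq:s}
s/d\to1\ \text{ and }\ \nabla s\to\mathbf n\ \text{ at }\partial\Omega,
\qquad |\nabla^2s|\lesssim\mu(s)/s,
\end{equation}
and, with $s_j=\partial_js$,
\begin{equation}\label{eq:gauss}
|s_l\,\xi s_j-s_j\,\xi s_l|^2\lesssim\LL_t(\xi),\qquad \xi\in\C^n,\quad 1\le j,l\le n.
\end{equation}
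\end{lemma}

\begin{proof}
Let $\zeta$ be the square of a smooth real radial function with compact support in the unit
ball, with $\int\zeta=1$. The function $t_0=-\log d$ is locally Lipschitz and, by Oka's lemma,
plurisubharmonic. For $\sigma\in\C$ with $0<|\sigma|<d(z)$, put
\[
J(z,\sigma)=\int\zeta(\tau)e^{t_0(z+\sigma\tau)}\,dV(\tau),\qquad E=\log|\sigma|+\log J .
\]
Then $J$ is smooth, depends only on $z$ and $|\sigma|$, is nondecreasing in $|\sigma|$,
and satisfies $1/d\le J\le1/(d-|\sigma|)$. Hence $\Sigma=\{|\sigma|J=1/2\}$ has the form
$\{|\sigma|=r(z)\}$, with $r$ smooth and $d/3\le r\le d/2$. Letting derivatives fall on
$\zeta$, we see that $A:=\partial E/\partial\log|\sigma|$ satisfies $1\le A\lesssim1$ on $\Sigma$.

Let $z_0$ be close to $\partial\Omega$ and put $d_0=d(z_0)$. Let $\ell$ be the distance to the
tangent hyperplane at a boundary point nearest to $z_0$. Then
$|d-\ell|\lesssim d_0\mu(d_0)$ on $\{|z-z_0|<d_0\}$. Dilate by $1/d_0$. On the set
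$|z-z_0|\le1/10$, $1/4\le|\sigma|\le2/3$, replacing $d$ by $\ell$ changes $J$ by
$O(\mu(d_0))$ in the $C^3$ norm. For $\ell$, the solution of $|\sigma|J=1/2$ is
$|\sigma|=c_0\ell$, where $c_0$ depends only on $\zeta$. By the implicit function theorem,
$r-c_0\ell=O(\mu(d_0))$ in the dilated $C^2$ norm. Thus $s=r/c_0$ satisfies \eqref{eq:s}.

At the point $(z,r(z))$ the vector $\tilde\xi=\xi+2(\xi r)\partial_\sigma$ is complex tangent to
$\Sigma$. Comparing the defining functions $E+\log2$ and $\log|\sigma|-\log r$, we get
$\LL_E(\tilde\xi)=A\LL_t(\xi)$. Let $\mathbb E$ denote the mean for the probability
measure $J^{-1}\zeta(\tau)e^{t_0(z+\sigma\tau)}dV(\tau)$, and put
$Y(\tau)=\tilde\xi\,[t_0(z+\sigma\tau)]$. Then
\[
A\LL_t(\xi)=\LL_{\log J}(\tilde\xi)\ge\mathbb E|Y-\mathbb EY|^2 .
\]
Indeed, for smooth $t_0$ the difference of the two sides is the mean of the Levi form of
$(z,\sigma)\mapsto t_0(z+\sigma\tau)$, and the Lipschitz case follows by mollifying $t_0$. In particular,
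$t$ is plurisubharmonic.

Finally, let $a_j=\sigma\,\partial_j\log J=-\mathbb E(\partial_j\zeta/\zeta)$. Since
$|\nabla\zeta|^2\lesssim\zeta$,
\[
|\tilde\xi a_j|^2=\bigl|\mathbb E\bigl((\partial_j\zeta/\zeta)(Y-\mathbb EY)\bigr)\bigr|^2
\lesssim\LL_t(\xi).
\]
On $\Sigma$ we have $a_j=-c_0A(\sigma/r)s_j$, which is bounded. As $\tilde\xi$ is tangent to $\Sigma$,
\[
a_l\,\tilde\xi a_j-a_j\,\tilde\xi a_l=c_0^2A^2(s_l\,\xi s_j-s_j\,\xi s_l)
\]
at $(z,r(z))$. This proves \eqref{eq:gauss}.
\end{proof}

Fix $\varepsilon_0>0$ with $|\nabla s|\ge1/2$ on $\{s\le2\varepsilon_0\}$. The sets
$D_\varepsilon=\{s>\varepsilon\}$, $0<\varepsilon\le2\varepsilon_0$, are pseudoconvex with smooth boundary.

\subsection{Carleson-type inequalities}
The next lemma adapts \cite[Lemma~2.2]{ChenXing} to our setting. Put
\[
M_F(\varepsilon)=\int_{\partial D_\varepsilon}F|\nabla s|\,d\sigma,\qquad
\Lambda(\varepsilon)=C_\Omega\int_0^\varepsilon\mu(x)\frac{dx}x,
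\]
where $d\sigma$ is surface measure and $C_\Omega$ is large.

\begin{lemma}\label{lem:carleson}
Let $0<\varepsilon\le\varepsilon_0$ and let $F\ge0$ be smooth and subharmonic near
$\overline{D_\varepsilon}$. Then $e^{-\Lambda}M_F$ is nonincreasing on
$[\varepsilon,2\varepsilon_0]$, and
\begin{equation}\label{eq:green}
\int_{D_\varepsilon}\bigl(F+(s-\varepsilon)\Delta F\bigr)\lesssim M_F(\varepsilon).
\end{equation}
If $\log F$ and $\psi$ are smooth and subharmonic near $\overline{D_\varepsilon}$ and $|\psi|\le K$, then
\begin{equation}\label{eq:carleson}
\int_{D_\varepsilon}(s-\varepsilon)F\bigl(K\Delta\psi+|\partial\psi|^2\bigr)\lesssim K^2M_F(\varepsilon).
\end{equation}
\end{lemma}

\begin{proof}
We have $M_F(x)=-\int_{D_x}\operatorname{div}(F\nabla s)$. The coarea formula, Green's formula and
\eqref{eq:s} give
\[
M_F'(x)=-\int_{D_x}\Delta F+\int_{\partial D_x}\frac{F\Delta s}{|\nabla s|}\,d\sigma
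\le-\int_{D_x}\Delta F+\Lambda'(x)M_F(x).
\]
This proves the monotonicity. Multiplying by $e^{-\Lambda}$ and integrating over
$[\varepsilon,2\varepsilon_0]$ bounds the second term in \eqref{eq:green}, because
$\min\{s,2\varepsilon_0\}-\varepsilon\gtrsim s-\varepsilon$. The integral of $F$ over
$\{\varepsilon<s<2\varepsilon_0\}$ is $O(M_F(\varepsilon))$ by the coarea formula. It controls
$\sup_{D_{2\varepsilon_0}}F$ by the submean inequality and the maximum principle. This proves
\eqref{eq:green}.

For \eqref{eq:carleson}, put $\psi_1=e^{\psi/K}$ and apply \eqref{eq:green} to $Fe^{\psi_1}$, using
\[
\Delta(Fe^{\psi_1})\ge F\Delta\psi_1\ge e^{-1}K^{-2}F\bigl(K\Delta\psi+|\partial\psi|^2\bigr).\qedhere
\]
\end{proof}

\subsection{Hardy spaces}
For $0<p<\infty$ and $h\in\mathcal O(\Omega)^m$ we set
\[
\|h\|_{H^p}^p=\limsup_{\varepsilon\downarrow0}\frac1\varepsilon\int_{\{d<\varepsilon\}}|h|^p,
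\]
and $H^p(\Omega)$ consists of the holomorphic functions for which this is finite.
For $C^2$ boundaries this is the norm used in \cite{Xing}, by the coarea formula and
\cite[Lemma~2.1]{Xing}. That lemma extends as follows.

\begin{lemma}\label{lem:hardy}
Put $I_\theta(h)=\theta\int_\Omega|h|^ps^{\theta-1}$. Then
\[
\|h\|_{H^p}^p=\lim_{\varepsilon\downarrow0}M_{|h|^p}(\varepsilon)=\lim_{\theta\downarrow0}I_\theta(h),
\qquad M_{|h|^p}(\varepsilon)\lesssim\|h\|_{H^p}^p\quad(\varepsilon\le\varepsilon_0).
\]
If $\theta_j\downarrow0$ and $h_j\in\mathcal O(\Omega)^m$ satisfy $\limsup I_{\theta_j}(h_j)\le K<\infty$, then a subsequence
converges locally uniformly to some $h$ with $\|h\|_{H^p}^p\le K$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:carleson} to $(|h|^2+\alpha)^{p/2}$ and let $\alpha\downarrow0$. Thus
$e^{-\Lambda}M_{|h|^p}$ is nonincreasing, and $\int_{D_\varepsilon}|h|^p\lesssim M_{|h|^p}(\varepsilon)$.
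Since $\Lambda\to0$, $|\nabla s|\to1$ and $s/d\to1$, the coarea formula gives the first assertions.
It also gives
\[
I_\theta(h)\ge c(\varepsilon)\,\varepsilon^\theta M_{|h|^p}(\varepsilon),
\]
where $c(\varepsilon)>0$ is independent of $h$ and $\theta$, and $c(\varepsilon)\to1$ as $\varepsilon\downarrow0$.
Hence $(h_j)$ is locally bounded, and any limit $h$ satisfies $c(\varepsilon)M_{|h|^p}(\varepsilon)\le K$.
\end{proof}

\subsection{Basic $\dbar$ estimates}
Let $D=D_\varepsilon$, let $\phi\in C^\infty(\overline D)$ be real, and let $g$ satisfy \eqref{eq:data}.
Let $\mathcal H_k$ be the space of $\C^m$-valued $(0,k)$-forms $\omega$ in $L^2(D,e^{-\phi})$
with $g\cdot\omega=0$, and write $(\cdot,\cdot)$ and $\|\cdot\|$ for its inner product and norm.
Denote by $T:\mathcal H_0\to\mathcal H_1$ and $S:\mathcal H_1\to\mathcal H_2$ the maximal
$\dbar$ operators. For $\omega=\sum\omega_\nu\,d\bar z_\nu\in\mathcal H_1$, each of the $m$ components
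$\omega^i=(\omega^i_1,\ldots,\omega^i_n)$ is a vector in $\C^n$. We write
\[
\LL_F(\omega)=\sum_i\LL_F(\omega^i),\qquad
\partial g\ip\omega=\sum_{i,\nu}(\partial_\nu g_i)\omega_\nu^i,\qquad
|\bar\nabla\omega|^2=\sum_{k,\nu}|\partial_{\bar k}\omega_\nu|^2,
\]
and $\Theta_g=\LL_{\log|g|^2}$. Skoda's inequality (\cite{Skoda}; see also \cite[Lemma~4.3]{ChenXing}) states that
\begin{equation}\label{eq:skoda}
|\partial g\ip\omega|^2\le q\,|g|^2\,\Theta_g(\omega)\qquad\text{if }g\cdot\omega=0 .
\end{equation}

\begin{lemma}[{cf.~\cite{Skoda}, \cite[\S4]{ChenXing}}]\label{lem:basic}
Every $\omega\in\Dom T^*\cap\ker S$ satisfies $\bar\nabla\omega\in L^2$ and
\begin{equation}\label{eq:basic}
\|T^*\omega\|^2\ge\int_D\bigl(\LL_\phi(\omega)-q\Theta_g(\omega)+|\bar\nabla\omega|^2\bigr)e^{-\phi}.
\end{equation}
If $\LL_\phi(\xi)-q\Theta_g(\xi)\ge|\xi|^2$, then $T$ has range $\ker S$, and every element of
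$\mathcal H_0$ orthogonal to $\ker T$ equals $T^*\omega$ for such an $\omega$.
\end{lemma}

\begin{proof}
Split a $\C^m$-valued test function into its part in $\mathcal H_0$ and a multiple of $\bar g$.
This shows that $\omega$ lies in the domain of the unconstrained adjoint $\dbar^{\,*}_\phi$, and that
\[
\dbar^{\,*}_\phi\omega=T^*\omega+\bar g\,|g|^{-2}(\partial g\ip\omega).
\]
The two terms are orthogonal. So \eqref{eq:basic} follows from \eqref{eq:skoda} and the
Morrey--Kohn--H\"ormander inequality \cite{Hormander65},
\[
\|\dbar^{\,*}_\phi\omega\|^2+\|\dbar\omega\|^2\ge\int_D\bigl(\LL_\phi(\omega)+|\bar\nabla\omega|^2\bigr)e^{-\phi}.
\]
The last assertion follows from \cite[Lemmas~4.1.1--4.1.2]{HormanderBook}.
\end{proof}

\section{Proof of Theorem~\ref{th:upper}}\label{sec:proof}

We use the following theorem of Harrington \cite{Harrington}: a bounded pseudoconvex domain
with Lipschitz boundary carries a plurisubharmonic function $\lambda$ with
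$-\lambda\asymp d^\eta$ for some $\eta>0$.

\begin{lemma}\label{lem:weight}
For $0<\varepsilon\le\varepsilon_0$ there is a smooth plurisubharmonic function $\Psi$ near
$\overline{D_\varepsilon}$ such that $|\Psi|\lesssim1$ and $\LL_\Psi\gtrsim\mu(s)\LL_t$.
\end{lemma}

\begin{proof}
After mollifying on a small scale, we may assume that $\lambda$ is smooth near
$\overline{D_\varepsilon}$, with $-\lambda\asymp s^\eta$ uniformly in $\varepsilon$. Put
\[
t_1=-\eta^{-1}\log(-\lambda),\qquad t_2=\log(e^t+e^{t_1}),\qquad a=e^{t-t_2}.
\]
Then $t_1-t$ and $t_2-t$ are bounded, $a\asymp1\asymp1-a$, and $\LL_{t_1}(\xi)\ge\eta|\xi t_1|^2$. Moreover,
\[
\LL_{t_2}(\xi)=a\LL_t(\xi)+(1-a)\LL_{t_1}(\xi)+a(1-a)|\xi t-\xi t_1|^2,\qquad
\xi t_2=\xi t_1+a(\xi t-\xi t_1).
\]
Hence $\LL_{t_2}\gtrsim\LL_t$ and $\LL_{t_2}(\xi)\ge2c_1|\xi t_2|^2$ with $c_1=c_1(\Omega)>0$. Let
\[
\kappa(x)=\int_0^\infty e^{-c_1\sqrt{1+(x-y)^2}}\,\mu(e^{-y})\,dy .
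\]
By the Dini condition, $\kappa$ is integrable on $\mathbb R$. Also $|\kappa'|\le c_1\kappa$ and
$\kappa(t_2)\gtrsim\mu(s)$. The function $\Psi=-\int_{t_2}^\infty\kappa(x)\,dx$ is therefore bounded, and
\[
\LL_\Psi(\xi)=\kappa(t_2)\LL_{t_2}(\xi)+\kappa'(t_2)|\xi t_2|^2\ge\tfrac12\kappa(t_2)\LL_{t_2}(\xi)
\gtrsim\mu(s)\LL_t(\xi).\qedhere
\]
\end{proof}

Since $\nabla s$ extends continuously to $\overline\Omega$, there is a smooth field
$X=\sum X_j\partial_j$ on $\C^n$ with $\re Xs\gtrsim1$ near $\partial\Omega$. Choose $B>0$ so large
that $N:=Xs+Bs$ satisfies $\re N\gtrsim1$ on all of $\Omega$. Our multiplier is
\[
b=N/s=B-Xt,\qquad \re b\asymp|b|\asymp1/s .
\]
It satisfies
\begin{equation}\label{eq:db}
\partial_{\bar\nu}b=-\sum_jX_j\,\partial_j\partial_{\bar\nu}t+b\,e_\nu,\qquad
e_\nu:=\sum_j(\partial_{\bar\nu}X_j)\frac{s_j}N .
\end{equation}
By \eqref{eq:s},
\[
\xi(s_j/N)=N^{-2}\sum_lX_l(s_l\,\xi s_j-s_j\,\xi s_l)+O(|\xi|).
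\]
Thus Lemma~\ref{lem:distance} gives, for $\mathbf e=(e_1,\ldots,e_n)$,
\begin{equation}\label{eq:e}
|\mathbf e|\lesssim1,\qquad |\xi\mathbf e|^2\lesssim\LL_t(\xi)+|\xi|^2,\qquad |X\mathbf e|\lesssim\mu(s)/s .
\end{equation}

\begin{lemma}\label{lem:pointwise}
For $0<\varepsilon\le\varepsilon_0$ there is a smooth plurisubharmonic function $\psi$ near
$\overline{D_\varepsilon}$ such that $|\psi|\lesssim1$ and, for all $\xi\in\C^n$,
\begin{equation}\label{eq:pointwise}
\frac{|\LL_t(X,\xi)|^2}{|b|^2}+2|\xi|\,|\xi\mathbf e|+(2|\mathbf e|^2+1)|\xi|^2\le\LL_{t+\psi}(\xi).
\end{equation}
\end{lemma}

\begin{proof}
It is enough to bound the left side by
\begin{equation}\label{eq:goal}
\LL_t(\xi)+C_\Omega\bigl(\mu(s)\LL_t(\xi)+|\xi|^2\bigr),
\end{equation}
for then a large multiple of $\Psi+|z|^2$ will serve as $\psi$. On a fixed compact subset of $\Omega$ this
bound is trivial. Near the boundary, \eqref{eq:s} gives
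\[
\LL_t(X)=\frac{|Xs|^2}{s^2}-\frac{\LL_s(X)}s=\bigl(1+O(\mu(s))\bigr)|b|^2\asymp s^{-2}.
\]
Write $\xi=\xi'+cX$ with $\LL_t(\xi',X)=0$. Then $\LL_t(\xi)=\LL_t(\xi')+|c|^2\LL_t(X)$, so that
$|c|^2s^{-2}\lesssim\LL_t(\xi)$ and
\[
\frac{|\LL_t(X,\xi)|^2}{|b|^2}=\frac{|c|^2\LL_t(X)^2}{|b|^2}
\le|c|^2\LL_t(X)+C_\Omega\mu(s)\LL_t(\xi).
\]
By \eqref{eq:e}, applied to $\xi'$ and to $X$,
\[
|\xi\mathbf e|\lesssim\LL_t(\xi')^{1/2}+|\xi|+|c|\mu(s)/s .
\]
Consequently
\[
2|\xi|\,|\xi\mathbf e|\le\LL_t(\xi')+C_\Omega\bigl(|\xi|^2+\mu(s)^2\LL_t(\xi)\bigr).
\]
Adding the two estimates gives the bound \eqref{eq:goal}.
\end{proof}

\begin{proposition}\label{prop:solve}
Let $g$ satisfy \eqref{eq:data} with $\delta\le e^{-1}$. Let $f\in\mathcal O(\Omega)$, and let $\chi$
be smooth and plurisubharmonic on $\Omega$. For $0<\varepsilon\le\varepsilon_0$ and $0<\theta\le1$ there is
$u$ on $D=D_\varepsilon$ such that
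\[
g\cdot u=0,\qquad\dbar u=v:=f\,\dbar(\bar g/|g|^2),\qquad
\theta\int_D|u|^2s^{\theta-1}e^{-\chi}\lesssim\delta^{-2q-2}|\log\delta|\,\mathcal E,
\]
where, with $\psi$ from Lemma~\ref{lem:pointwise},
\[
\mathcal E=\int_D\Bigl[|f|^2+(s-\varepsilon)\Bigl(|\partial f-f\partial\chi|^2
+|f|^2|\partial\psi|^2+\delta^2|f|^2\frac{|\partial g|^2}{|g|^4}\Bigr)\Bigr]e^{-\chi}.
\]
\end{proposition}

\begin{proof}
Put $\gamma=|\log\delta|^{-1}$ and
\[
\varphi=(1+\theta)\psi+(q+\gamma)\log|g|^2+\chi,\qquad\phi=(1+\theta)t+\varphi .
\]
Then
\begin{equation}\label{eq:weights}
e^{-\phi}=s^{1+\theta}e^{-\varphi},\qquad e^{-\chi}\lesssim e^{-\varphi}\lesssim\delta^{-2q}e^{-\chi}.
\end{equation}
We have $v\in\ker S$, so Lemmas~\ref{lem:basic} and \ref{lem:pointwise} provide $u_0$ with $Tu_0=v$.
On $D$ the function $b$ is bounded and $\re b$ has a positive lower bound. By the Lax--Milgram lemma
there is $k_0\in\ker T$ with $(bk_0,k)=(bu_0,k)$ for all $k\in\ker T$. Let $u=u_0-k_0$. Then $Tu=v$ and
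$bu\perp\ker T$, so that
\[
U:=bu=T^*\omega\quad\text{for some }\omega\in\Dom T^*\cap\ker S .
\]
Since $\bar\nabla\omega\in L^2$, the function $\beta=\sum_\nu\bar e_\nu\omega_\nu$ belongs to $\Dom T$.
By \eqref{eq:db},
\begin{equation}\label{eq:identity}
\|U\|^2=(TU,\omega)=(bv,\omega)-\sum_i\int_Du^i\LL_t(X,\omega^i)e^{-\phi}+(U,\beta).
\end{equation}
For the middle term we use
\[
2|u^i\LL_t(X,\omega^i)|\le\frac{|U^i|^2}{1+\theta}+(1+\theta)\frac{|\LL_t(X,\omega^i)|^2}{|b|^2}.
\]
The last term equals $(\omega,T\beta)$, whence
\[
2|(U,\beta)|\le\int_D\Bigl(2\sum_i|\omega^i|\,|\omega^i\mathbf e|+2|\mathbf e|^2|\omega|^2
+\tfrac12|\bar\nabla\omega|^2\Bigr)e^{-\phi};
\]
here $\omega^i\mathbf e$ is the derivative of $\mathbf e$ along $\omega^i$.
Inserting these bounds and \eqref{eq:pointwise} into \eqref{eq:identity}, we obtain
\[
2\|U\|^2\le2|(bv,\omega)|+\frac{\|U\|^2}{1+\theta}
+\int_D\bigl((1+\theta)\LL_{t+\psi}(\omega)+\tfrac12|\bar\nabla\omega|^2\bigr)e^{-\phi}.
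\]
By \eqref{eq:basic}, the last integral is at most $\|U\|^2-Q$, where
\[
Q=\int_D\bigl(\gamma\Theta_g(\omega)+\tfrac12|\bar\nabla\omega|^2\bigr)e^{-\phi}.
\]
Therefore
\begin{equation}\label{eq:main}
\frac\theta{1+\theta}\|U\|^2+Q\le2|(bv,\omega)|.
\end{equation}

It remains to estimate the right side. Put
\[
\varrho=\frac{s^{1+\theta}-\varepsilon^{1+\theta}}{1+\theta},\qquad W=f|g|^{-2}e^{-\varphi}.
\]
Then $bs^{1+\theta}=X\varrho+Bs^{1+\theta}$. Since $g\cdot\omega=0$, the pointwise inner product of $v$ and $\omega$ is
$f|g|^{-2}\,\overline{\partial g\ip\omega}$. As $\varrho$ vanishes on $\partial D$ and
$\bar\nabla\omega\in L^2$, we may integrate by parts:
\[
(bv,\omega)=\int_D\bigl((Bs^{1+\theta}-\varrho\operatorname{div}X)W-\varrho\,XW\bigr)\,
\overline{\partial g\ip\omega}-\int_D\varrho\,W\,\overline{\partial g\ip\bar X\omega},
\]
where $\operatorname{div}X=\sum\partial_jX_j$. Here $\varrho^2s^{-1-\theta}\lesssim s-\varepsilon$, and
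\[
|XW|\lesssim|g|^{-2}e^{-\varphi}\bigl(|\partial f-f\partial\chi|+|f||\partial\psi|+|f||\partial g|/|g|\bigr).
\]
Use \eqref{eq:skoda} in the first integral and
$|\partial g\ip\bar X\omega|\lesssim|\partial g||\bar\nabla\omega|$ in the second. The Cauchy--Schwarz
inequality and \eqref{eq:weights} give
\[
|(bv,\omega)|^2\lesssim\gamma^{-1}\delta^{-2q-2}\,\mathcal E\,Q .
\]
By \eqref{eq:main}, $\theta\|U\|^2\lesssim\gamma^{-1}\delta^{-2q-2}\mathcal E$. Since
$|U|^2e^{-\phi}\gtrsim|u|^2s^{\theta-1}e^{-\chi}$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
Let $f\in H^p(\Omega)$ with $\|f\|_{H^p}=1$, and fix $\theta$ and $\varepsilon$. As in \cite{Xing}, for $\alpha>0$ we take
\[
\chi=(1-p/2)\log(|f|^2+\alpha),\qquad F=(|f|^2+\alpha)^{p/2}.
\]
Then $|f|^2e^{-\chi}\le F$, and $\lim_{\alpha\downarrow0}M_F(\varepsilon)\lesssim1$ by Lemma~\ref{lem:hardy}.
The function $\psi_g=\log((|g|^2+\delta^2)/2)$ satisfies $|\psi_g|\le2|\log\delta|$ and
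$\Delta\psi_g\ge\delta^2|\partial g|^2/|g|^4$. By Lemma~\ref{lem:carleson}, the three terms of $\mathcal E$
which contain the factor $|f|^2$ contribute $O(|\log\delta|)$ when $\alpha$ is small. For the remaining term,
\[
|\partial f-f\partial\chi|^2e^{-\chi}
=\Bigl(\frac{\alpha+p|f|^2/2}{\alpha+|f|^2}\Bigr)^2|\partial f|^2e^{-\chi}\le|f|^{p-2}|\partial f|^2,
\]
and the left side tends a.e.\ to $\frac14p^2|f|^{p-2}|\partial f|^2$ as $\alpha\downarrow0$. By \eqref{eq:green} and Fatou's lemma,
\[
\int_{D_\varepsilon}(s-\varepsilon)\,p^2|f|^{p-2}|\partial f|^2\lesssim1 .
\]
Dominated convergence now shows that $\mathcal E\lesssim|\log\delta|$ for all small $\alpha$. Choose such an $\alpha$ for which also
\[
\theta\int_{D_\varepsilon}Fs^{\theta-1}\le I:=I_\theta(f)+\varepsilon .
\]

Let $u$ be given by Proposition~\ref{prop:solve}. Then $h=f\bar g/|g|^2-u$ is holomorphic on
$D_\varepsilon$, $g\cdot h=f$, and $|h|^2=|f|^2/|g|^2+|u|^2$. With $K=C_\Omega\delta^{-q-1}|\log\delta|$ we get
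\[
\theta\int_{D_\varepsilon}|h|^2e^{-\chi}s^{\theta-1}\le\delta^{-2}I+K^2 .
\]
Since $|h|^p=(|h|^2e^{-\chi})^{p/2}F^{1-p/2}$, H\"older's inequality gives
\[
\theta\int_{D_\varepsilon}|h|^ps^{\theta-1}\le(\delta^{-2}I+K^2)^{p/2}I^{1-p/2}.
\]
Let $\varepsilon\downarrow0$. Montel's theorem and Fatou's lemma produce a solution $h_\theta$ on $\Omega$
for which $I_\theta(h_\theta)$ obeys this bound with $I=I_\theta(f)$. Finally, let $\theta\downarrow0$.
By Lemma~\ref{lem:hardy}, $I_\theta(f)\to1$ and there is a solution with
$\|h\|_{H^p}\le(\delta^{-2}+K^2)^{1/2}$. None of the constants depends on $p$ or $m$.
\end{proof}

\section{An example on the disc where the bound is attained}\label{sec:disc}

In this section, integrals, measures and norms on $\T=\partial\D$ refer to normalized arc length. Let
$A^\infty=\mathcal O(\D)\cap C^\infty(\overline\D)$, and let $R$ be a large number. We first construct
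factors which are almost invisible inside the disc, but which change the boundary phase in a prescribed way.

\begin{lemma}\label{lem:factor}
Let $\kappa\in C^\infty(\T)$ with $1/100\le\kappa\le1$. There is a sequence $\beta_k\in A^\infty$ such that
\begin{enumerate}
\item $\beta_k\to1$ locally uniformly in $\D$;
\item $1\le|\beta_k|\le R$ on $\T$, and $|\beta_k|=1$ wherever $\kappa=1$;
\item $|\beta_k|=1$ on $\T$ outside a closed set of measure at most $4/\log R$;
\item $\beta_k^{-j}\to\kappa^j$ weak-$*$ in $L^\infty(\T)$ for every integer $j\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi=-\frac12\log\kappa$, so that $0\le\chi\le3$. Choose $\sigma\in C^\infty(\T)$ with mean $1$, with
$0\le\sigma\le\frac13\log R$, and with support of measure at most $4/\log R$. Let $\Phi,O_N\in A^\infty$ be the outer functions,
positive at $0$, such that
\[
\log|\Phi(w)|=-\chi(w),\qquad\log|O_N(w)|=\chi(w)\sigma(w^N),\qquad w\in\T .
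\]
Since $\sigma(w^N)\to1$ weakly, $O_N\to1/\Phi$ locally uniformly. By Carath\'eodory's theorem
\cite[Theorem~I.2.1]{Garnett}, $\Phi$ is a locally uniform limit of finite Blaschke products $B_k$.
Every product $B_kO_N$ satisfies (2) and (3).

A bounded sequence in $H^\infty$ which converges locally uniformly also converges weak-$*$ on $\T$. Hence
\[
(B_kO_N)^{-j}=\overline{B_k}^{\,j}O_N^{-j}\xrightarrow[N\to\infty]{}\overline{B_k}^{\,j}\Phi^j
\xrightarrow[k\to\infty]{}|\Phi|^{2j}=\kappa^j .
\]
The weak-$*$ topology on the unit ball is metrizable, so a diagonal sequence $\beta_k=B_kO_{N(k)}$ satisfies (1) and (4).
\end{proof}

\begin{proposition}\label{prop:pair}
There are absolute constants $c,R_0>0$ with the following property. For every integer $a\ge1$ and every $R\ge R_0$
there are $x,y\in A^\infty$ such that
\begin{equation}\label{eq:pair}
\max\{|x|,|y|\}>\tfrac12\ \text{ on }\overline\D,\qquad
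R\le|x|\le3R\ \text{ and }\ 1\le|y|\le R\ \text{ on }\T,
\end{equation}
and
\begin{equation}\label{eq:residue}
\Bigl|\sum_{x=0}\Res\frac1{xy^a}\Bigr|\ge c\log R .
\end{equation}
\end{proposition}

\begin{proof}
Call $(x,y,E)$ \emph{admissible} if $x,y\in A^\infty$, the set $E\subset\T$ is closed, and
\[
\max\{|x|,|y|\}>\tfrac12\ \text{ on }\overline\D,\qquad
1\le|x|,|y|\le R\ \text{ on }\T,\qquad|x|=|y|=1\ \text{ on }\T\setminus E .
\]
Let $I$ and $I'$ be the sums of the residues of $1/(xy^a)$ at the zeros of $x$ and of $y$, respectively. Then
\begin{equation}\label{eq:total}
I+I'=\int_\T V,\qquad V(w):=\frac w{x(w)y(w)^a},\qquad|V|\le1\ \text{ on }\T.
\end{equation}

Suppose that $\kappa=1$ on $E$, and replace $x$ by $x\beta_k$. The set $\{|y|\le1/2\}$ is compact in $\D$, and
$\beta_k\to1$ uniformly near it. So for large $k$ the new triple is admissible, once $E$ is enlarged by a set of
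measure at most $4/\log R$. Moreover $I'$ changes by $o(1)$ as $k\to\infty$. By \eqref{eq:total}, $I$ changes by
\begin{equation}\label{eq:gain}
\int_\T V(\kappa-1)+o(1).
\end{equation}
In the same way we may replace $y$ by $y\beta_k$, and then $I$ changes by $o(1)$.

Start from $x=y=1$, $E=\varnothing$, and perform $\lfloor(\log R)/1000\rfloor$ rounds of the two steps below.
Throughout, $|E|<\epsilon:=1/100$. Before each step choose $\zeta\in C^\infty(\T)$ with $0\le\zeta\le1$,
$\zeta=0$ on the current set $E$, and $\int_\T(1-\zeta)<\epsilon$.

\emph{Step 1.} Multiply $y$ by $\beta_k$, where $\kappa=1-(1-\epsilon)\zeta$. Since
$|\int_\T V^j\kappa^{aj}|\le\int_\T\kappa<2\epsilon$, for large $k$ the new function $V$ satisfies
\[
\Bigl|\int_\T V\Bigr|<2\epsilon,\qquad\Bigl|\int_\T V^2\Bigr|<2\epsilon .
\]

\emph{Step 2.} Multiply $x$ by $\beta_k$, where $\kappa=1-\frac14\zeta(1-\re V)$. We have
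$2(\re V)^2=|V|^2+\re V^2$, and $|V|=1$ outside $E$. Hence the integral in \eqref{eq:gain} has real part
\[
\frac14\int_\T\zeta\bigl((\re V)^2-\re V\bigr)
\ge\frac14\Bigl(\frac{1-\epsilon}2-\epsilon-2\epsilon-2\epsilon\Bigr)>\frac1{10}.
\]

With $k$ large in both steps, each round increases $\re I$ by at least $1/10$.
After the last round, replace $x$ by $x+2Rw^N$ with $N$ large. Since $w^N\to0$ locally uniformly,
\eqref{eq:pair} holds and $I'$ changes by at most $1$. By \eqref{eq:total}, $I$ changes by at most $3$.
This proves \eqref{eq:residue}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:disc}]
Apply Proposition~\ref{prop:pair} with $a=1$ and $R=1/(8\delta)$. Then $g=(x,y)/(4R)$ satisfies
\eqref{eq:data}. Put $\Gamma(f)=\sum_{x=0}\Res\,(f/(xy))$. If $g\cdot h=f$, then $h_2/x=4Rf/(xy)-h_1/y$.
Integrating $h_2/x$ over circles tending to $\T$, where $|x|\ge R$, we get
\begin{equation}\label{eq:Gamma}
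4R^2|\Gamma(f)|\le\|h_2\|_{H^1}.
\end{equation}
As $|\Gamma(1)|\ge c\log R$, this proves the theorem for $p\ge1$.

For $p<1$ we use the usual truncation by an outer function. Theorem~\ref{th:upper} and \eqref{eq:Gamma} give
$|\Gamma(f)|\le C\log R\,\|f\|_{H^2}$ for all $f\in H^2$. Let $g\cdot h=1$ with $h\in H^p(\D)^2$. Put $K=2cR^2\log R$, and
let $\Phi$ be outer with $\Phi(0)>0$ and $|\Phi|=\min\{1,K/|h_2|\}$ on $\T$. Then $\|\Phi h_2\|_{H^\infty}\le K$,
so $|\Gamma(\Phi)|\le\frac c2\log R$ by \eqref{eq:Gamma}. It follows that $\|1-\Phi\|_{H^2}\ge c/(2C)$. On the other hand,
\[
\|1-\Phi\|_{H^2}^2\le2(1-\Phi(0))\le2\int_\T\log^+\frac{|h_2|}K\le\frac2p\Bigl(\frac{\|h_2\|_{H^p}}K\Bigr)^p .
\]
Hence $\|h_2\|_{H^p}\ge c_pK$.
\end{proof}

\section{Examples in all dimensions where the bound is attained}\label{sec:lower}

Let $q\ge2$ and $a=q+1$. Write $Z=(Z_1,Z')\in\C\times\C^{q-1}$, and put
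\[
P(Z)=Z_1^a+\cdots+Z_q^a .
\]
The hypersurface $\{P=0\}\subset\mathbb P^{q-1}$ is smooth, and $q/a<1$. Hence $(|P|/|Z|^a)^{-2q/a}$ is integrable
for the Fubini--Study volume. In the chart $Z=(1,z)$ this reads
\begin{equation}\label{eq:volume}
\int_{\C^{q-1}}|P(1,z)|^{-2q/a}\,dV(z)<\infty .
\end{equation}

For large $R$, let $\log\mathcal N$ be a regularized maximum of $\frac1a\log|P|$ and $\log(|Z|/R)$ which equals the
maximum when the two arguments differ by at least $\log2$. Then $\log\mathcal N$ is smooth and plurisubharmonic on
$\C^q\setminus\{0\}$, we have $\mathcal N(uZ)=|u|\mathcal N(Z)$ for $u\in\C$, and
\begin{equation}\label{eq:gauge}
\max\{|P|^{1/a},|Z|/R\}\le\mathcal N\le\max\{|P|^{1/a},2|Z|/R\}.
\end{equation}
Our model domain is $\mathcal B=\{\mathcal N<1\}$. In the next two lemmas the constants depend only on $q$.

\begin{lemma}\label{lem:model}
There is $G\in\mathcal O(\mathcal B)^{q+1}$ with $1/2\le|G|\le12R$ such that every holomorphic solution of
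$G\cdot H=1$ on $\mathcal B$ satisfies
\[
\liminf_{r\uparrow1}\frac1{1-r}\int_{\{r<\mathcal N<1\}}|H|^2\gtrsim(R^q\log R)^2 .
\]
\end{lemma}

\begin{proof}
Take $x,y$ from Proposition~\ref{prop:pair}, as functions of $\tau\in\D$, and put $Y=8e^{i\vartheta}y$.
Near the zeros of $x$ we have $|Y|>4$, so $(Y^a-\tau)^{-1}=\sum_{j\ge0}\tau^jY^{-a(j+1)}$. The mean over $\vartheta$ of
$e^{ia\vartheta}(Y^a-\tau)^{-1}$ is therefore $(8y)^{-a}$. By \eqref{eq:residue} we can fix $\vartheta$ such that
\begin{equation}\label{eq:residue2}
\Bigl|\sum_{x=0}\Res\frac1{x\,(\tau-Y^a)}\Bigr|\gtrsim\log R .
\end{equation}
Define
\[
G=(G_0,\ldots,G_q)=\bigl(x(P),\,Z_1-Y(P),\,Z_2,\ldots,Z_q\bigr).
\]
Clearly $|G|\le12R$ on $\mathcal B$. If $|x(P)|\le1/2$ and $|Z'|\le1/2$, then $|Y(P)|>4$ and
$|Z_1|^a\le1+|Z'|^a\le2$. Thus $|G|\ge1/2$ on $\mathcal B$.

Let $G\cdot H=1$. If $|\tau|<1$ and $|Z'|<R/8$, every solution $Z_1$ of $P(Z)=\tau$ has $|Z|\le1+2|Z'|<R/2$,
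so $Z\in\mathcal B$ by \eqref{eq:gauge}. Consider the trace
\[
A(\tau,Z')=\sum_{P(Z_1,Z')=\tau}\frac{H_1(Z)}{aZ_1^{a-1}} .
\]
It is the sum of the residues of $H_1/(P-\tau)$ in the variable $Z_1$, and hence is holomorphic for all such $(\tau,Z')$.
For $Z'=0$ and $\tau$ near a zero of $x$, we have $H_1=(1-x(\tau)H_0)/(Z_1-Y(\tau))$ at the roots.
By partial fractions, $A(\tau,0)-(\tau-Y^a)^{-1}$ is divisible by $x$ there. So the sum of the residues of
$A(\tau,0)/x(\tau)$ is the sum in \eqref{eq:residue2}. Since $|x|\ge R/2$ near $\T$, the mean of $|A(\tau,0)|$ over
every circle $|\tau|=\mathrm{const}$ close to $\T$ is $\gtrsim R\log R$. By the submean inequality in $Z'$, for $r$ close to $1$,
\[
(1-r)(R\log R)^2R^{2q-2}\lesssim\int_{\{r^a<|\tau|<1,\ |Z'|<R/8\}}|A|^2\le a\int_{\{r<\mathcal N<1\}}|H_1|^2 .
\]
The last step uses the Cauchy--Schwarz inequality and the fact that $Z\mapsto(P,Z')$ has real Jacobian $|aZ_1^{a-1}|^2$.
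\end{proof}

We now pass to Hartogs coordinates $Z=\pi(u,z):=u\cdot(1,z)$ and truncate. Put $\psi(z)=\log\mathcal N(1,z)$.
This is a smooth plurisubharmonic function on $\C^{q-1}$, and by \eqref{eq:gauge}
\begin{equation}\label{eq:psi}
\psi(z)\ge\tfrac1a\log|P(1,z)|,\quad\text{with equality for }|z|\le\tfrac12 .
\end{equation}
For $1<L\le\infty$ let $U_L=\{(u,z):|z|<L,\ |u|e^{\psi(z)}<1-1/L\}$. For $h=\sum_{l\ge0}h_l(z)u^l$ holomorphic on $U_L$, set
\[
\|h\|_L^2=\sum_{l\ge0}(1-1/L)^{2l}\int_{\{|z|<L\}}|h_l|^2e^{-2l\psi}.
\]

\begin{lemma}\label{lem:truncate}
There is a finite $L=L(R)>1$ such that every holomorphic solution of $(G\circ\pi)\cdot h=u^q$ on $U_L$ satisfies
$\|h\|_L\gtrsim R^q\log R$.
\end{lemma}

\begin{proof}
Suppose that there are solutions with $\|h\|_L\le K$ for arbitrarily large $L$. They are locally bounded in $L^2$. A limit
is a solution $h$ on $U_\infty$, and $\sum_l\int_{\C^{q-1}}|h_l|^2e^{-2l\psi}\le K^2$ by Fatou's lemma. The coefficient $h_0$ is entire
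and square integrable, so it vanishes.

The map $\pi$ sends $U_\infty\setminus\{u=0\}$ biholomorphically onto $\mathcal B\setminus\{Z_1=0\}$, with real Jacobian
$|u|^{2q-2}$. Define $H$ by $H\circ\pi=u^{-q}h$. For $0\le r<1$,
\[
\int_{\{r<\mathcal N<1\}}|H|^2\asymp\sum_{l\ge1}\frac{1-r^{2l}}{2l}\int_{\C^{q-1}}|h_l|^2e^{-2l\psi}\le(1-r)K^2 .
\]
In particular $H$ is square integrable, so it extends holomorphically to $\mathcal B$, and $G\cdot H=1$.
Lemma~\ref{lem:model} gives $K\ge c_qR^q\log R$. The lemma therefore holds with the constant $c_q/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Adding zero generators if necessary, we may assume that $m=q+1$ and $1\le q\le n$. Use coordinates
$(w,z,z')\in\C\times\C^{q-1}\times\C^{n-q}$. Let $\varpi$ be smooth and convex, with $\varpi=0$ on $(-\infty,1]$ and
$\varpi(4)=1$. For a smooth plurisubharmonic function $\varphi$ on $\C^{q-1}$, put
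\[
\Omega=\{\rho<0\},\qquad\rho=|w|^2e^{2\varphi(z)}+\varpi(|z|^2+|z'|^2)-1 .
\]
Then $\Omega$ is a bounded Hartogs domain, $\rho$ is plurisubharmonic, and $d\rho\ne0$ on $\partial\Omega$.

If $q=1$, take $\varphi=0$. The part of $\Omega$ over $\{|z'|<1\}$ is $\D\times\{|z'|<1\}$. The assertion follows by
taking $f=1$ and applying Theorem~\ref{th:disc} on each of these discs.

Let $q\ge2$. Put $R_j=2^jR_*$ for $j\ge1$, with $R_*$ large, and let $\mathcal B_j$, $G_j$, $\psi_j$, $L_j$ be the objects constructed above
for $R=R_j$. Set $\eta_j=1/(4L_j)$, $r_0=1$ and $r_j=r_{j-1}/(2L_j)$. Choose positive integers $N_j$, with $N_{j+1}$ divisible by $aN_j$, which grow
so fast that
\[
\varphi(z)=\sum_{j\ge1}\frac{\psi_j(z/r_j)}{N_j}
\]
converges in $C^\infty(\C^{q-1})$, and
\[
N_j\sum_{i>j}\frac{|\psi_i(z/r_i)|}{N_i}\le\eta_j\qquad\text{for }|z|\le2,\quad j\ge1 .
\]
This fixes $\Omega$. Consider the polynomials
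\[
u_j=e^{-\eta_j}w^{N_j}\prod_{i<j}P(1,z/r_i)^{N_j/(aN_i)}.
\]
If $|z|<L_jr_j$, then $|z/r_i|\le1/2$ for all $i<j$. Thus \eqref{eq:psi} and $e^{-2\eta_j}\ge1-1/L_j$ give
\begin{align}
|u_j|e^{\psi_j(z/r_j)}&\le(|w|e^{\varphi(z)})^{N_j}&&\text{for }|z|\le2,\label{eq:up}\\
|u_j|e^{\psi_j(z/r_j)}&\ge(1-1/L_j)(|w|e^{\varphi(z)})^{N_j}&&\text{for }|z|<L_jr_j.\label{eq:down}
\end{align}
By \eqref{eq:up}, $\pi(u_j,z/r_j)$ maps $\Omega$ into $\mathcal B_j$. We take
\[
g=\frac1{12R_j}\,G_j\bigl(\pi(u_j,z/r_j)\bigr),\qquad f=u_j^q .
\]
Then $g$ satisfies \eqref{eq:data} for every $\delta\le1/(24R_j)$. The constants below do not depend on $j$.

The boundary of $\Omega$ is given by $|w|^2=\omega(z,z')$ with $\omega$ smooth. So the projection of surface measure to the
$(z,z')$-space has a bounded density, proportional to $(\omega+|\nabla\omega|^2/4)^{1/2}$. By \eqref{eq:up}, \eqref{eq:psi} and \eqref{eq:volume},
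\begin{equation}\label{eq:f}
\|f\|_{H^2}^2=\int_{\partial\Omega}|f|^2d\sigma\lesssim\int_{\C^{q-1}}|P(1,z/r_j)|^{-2q/a}\,dV(z)\lesssim r_j^{2q-2}.
\end{equation}

Now let $h=\sum_kh^{(k)}(z,z')w^k$ be a holomorphic solution of $g\cdot h=f$. Over the ball $|z|^2+|z'|^2<1$, the set
$\{d<\varepsilon\}$ contains $\{e^{-\varphi}-\varepsilon<|w|<e^{-\varphi}\}$. Hence
\[
\|h\|_{H^2}^2\gtrsim\sum_k\int_{\{|z|^2+|z'|^2<1\}}|h^{(k)}|^2e^{-2k\varphi}.
\]
Since $g$ and $f$ depend on $w$ only through $w^{N_j}$, the terms with $N_j\mid k$ again form a solution. Fix $z'$ with
$|z'|<1/2$. For $|z|<L_jr_j$, write this solution as $\sum_l\tilde h_l(z/r_j)u_j^l$. By \eqref{eq:down}, the series
$\tilde h=\sum_l\tilde h_lu^l$ converges on the set $U_{L_j}$ of the $j$th model, where it solves
$(G_j\circ\pi)\cdot\tilde h=12R_ju^q$. Again by \eqref{eq:down},
\[
|h^{(lN_j)}(z,z')|\,e^{-lN_j\varphi(z)}\ge(1-1/L_j)^l\,|\tilde h_l(z/r_j)|\,e^{-l\psi_j(z/r_j)} .
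\]
Apply Lemma~\ref{lem:truncate} and integrate over $z'$. Together with \eqref{eq:f}, this gives
\[
\|h\|_{H^2}^2\gtrsim r_j^{2q-2}(R_j^{q+1}\log R_j)^2\gtrsim(R_j^{q+1}\log R_j)^2\,\|f\|_{H^2}^2 .
\]
For a given small $\delta$, choose $j$ with $1/(48R_j)<\delta\le1/(24R_j)$. The theorem follows.
\end{proof}

\end{document}
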